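\documentclass[11pt,reqno]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,titlesec}
\usepackage[colorlinks]{hyperref}
\titleformat{\subsection}[runin]{\normalfont\bfseries}{\thesubsection.}{.5em}{}[.]
\titleformat{\subsubsection}[runin]{\normalfont\itshape}{}{0em}{}[.]
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cF}{\mathcal F}
\newcommand{\cU}{\mathcal U}
\newcommand{\cE}{\mathcal E}
\newcommand{\cA}{\mathcal A}
\newcommand{\dd}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{Tr}
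\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\capa}{cap}

\title{\bf\Large Local limits and the spectra of sparse non-Hermitian matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study non-Hermitian matrices with an arbitrary deterministic part and continuous independent disorder on the diagonal. We prove that the logarithmic determinant equals, up to a small error per site, the infimum of the regularized Hermitized determinant over deterministic diagonal similarities. It follows that the eigenvalue distribution converges to the Brown measure of the local limit on all vertex-transitive graphs and all expanders of bounded degree, and for all sparse complex symmetric models. In particular, we obtain the density of states of the Hatano--Nelson model in every dimension, and the amoeba formula for disordered lattices with open boundaries. We also prove the oriented Kesten--McKay law for every locally tree-like regular digraph with random phases, and for an explicit sequence of Cayley digraphs with no randomness at all.
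\end{abstract}

\section{Introduction and main results}

This paper asks how far the eigenvalues of a large sparse matrix are determined by its local structure. For an $N\times N$ matrix $X$ with eigenvalues $\lambda_1,\dots,\lambda_N$, put $L_X=N^{-1}\sum_j\delta_{\lambda_j}$.

For Hermitian matrices the local structure determines the limit of $L_X$. For example, McKay's theorem \cite{McKay} applies to \emph{every} sequence of $d$-regular graphs with few short cycles. For digraphs, He and Huang \cite{HH} recently proved the conjecture of Bordenave and Chafa\"{\i} \cite{BC}: the eigenvalues of a uniformly random $d$-regular digraph follow the oriented Kesten--McKay law $\mu_d$, whose density is
\[
 h_d(z)=\frac{d^2(d-1)}{\pi(d^2-|z|^2)^2}\,\mathbf 1_{\{|z|<\sqrt d\}}\,.
\]
Their proof exchanges far-apart edges, so it needs the graph itself to be random at long range. It gives no information on a lattice, a Cayley graph, or a prescribed expander.

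To state the general question, let $x$ be an element of a tracial $W^*$-probability space $(\mathcal M,\tau)$. We say that $X_N$ \emph{converges to $x$ in $*$-moments} if $N^{-1}\E\tr w(X_N,X_N^*)\to\tau(w(x,x^*))$ for every word $w$. This holds whenever the associated weighted graphs have bounded degrees and weights and converge in the Benjamini--Schramm sense. The logarithmic potential and the Brown measure \cite{Brown} of $x$ are
\[
 U_x(z)=\tau(\log|x-z|)\,,\qquad \mu_x=\frac1{2\pi}\Delta U_x\,.
\]
The measure $\mu_d$ is the Brown measure of a sum of $d$ free Haar unitaries \cite{HL}.

\begin{problem}\label{prob}
Suppose that sparse matrices $X_N$ converge to $x$ in $*$-moments. When does $L_{X_N}$ converge to $\mu_x$?
\end{problem}

This does not always happen. There are locally tree-like $d$-regular digraphs with $L_{X_N}\to\delta_0$ (Proposition~\ref{prop:counter}). Disorder does not always help either. The asymmetric chain of Hatano and Nelson \cite{HN} with a random real potential has real spectrum on an interval, but can have complex spectrum on a ring, although the two have the same local limit. The reason is that on an interval a diagonal similarity removes the asymmetry. This is known as the skin effect. We shall show that, in the presence of continuous disorder, it is the only obstruction.

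Fix constants $K\geq1$ and $0<s<1$. Call a complex random variable $\xi$ \emph{diffuse} if
\[
 |\xi|\leq K\quad\text{almost surely}\,,\qquad \sup_{a\in\C}\E|\xi-a|^{-s}\leq K\,.
\]
For suitable $K$ and $s$, this includes bounded real variables with a bounded density, and uniform phases. We use three properties of a random matrix $X$.
\begin{itemize}
\item $X$ is \emph{admissible} if its entries are independent, each entry is deterministic or diffuse, and each row has at most $K$ random entries.
\item $X$ is \emph{disordered} if it is admissible and all its diagonal entries are diffuse.
\item $X$ is \emph{sparse} if its entries are bounded by $K$, and each row and column has at most $K$ entries that are not identically zero.
\end{itemize}
A pair $(i,j)$ with $i\neq j$ is a \emph{strong arc} if $X_{ij}$ is diffuse, or is deterministic with $|X_{ij}|\geq1/K$. The size $N$ may run through any sequence tending to infinity. Our first main result is the following.

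\begin{theorem}\label{thm:brown}
Let $X_N$ be sparse disordered matrices converging to $x$ in $*$-moments. Suppose that one of the following holds for all $N$.
\begin{enumerate}
\item[(i)] The law of $X_N$ is invariant under a transitive group of permutations, acting simultaneously on rows and columns.
\item[(ii)] $X_N^{\mathsf T}$ has the same law as $X_N$.
\item[(iii)] Every set $S$ of at most $N/2$ indices has at least $|S|/K$ strong arcs entering it and at least $|S|/K$ strong arcs leaving it.
\end{enumerate}
Then $L_{X_N}\to\mu_x$ weakly in probability. Moreover, $N^{-1}\log|\det(X_N-z)|\to U_x(z)$ in probability for every $z\in\C$.

In case (i), the diffuse diagonal may be replaced by diffuse entries $X_{i,\pi(i)}$, where $\pi$ is a permutation commuting with the group.
\end{theorem}

Case (i) covers every finite-range convolution operator with an i.i.d.\ diffuse potential, on the finite quotients of any residually finite group. Case (ii) covers Schr\"odinger operators with complex potentials on arbitrary bounded-degree graphs. Case (iii) covers arbitrary bounded-degree expanders. The disorder may also be sent to zero.

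\begin{corollary}\label{cor:noise}
Let $A_N$ be deterministic sparse matrices that converge to $x$ in $*$-moments and satisfy (i), (ii) or (iii). Let $\Theta_N$ be diagonal with independent uniform phases. Then, for every bounded continuous $f$,
\[
 \lim_{\delta\downarrow0}\limsup_{N\to\infty}
 \E\Big|\int f\,\dd L_{A_N+\delta\Theta_N}-\int f\,\dd\mu_x\Big|=0\,.
\]
\end{corollary}

We next treat lattices, where the skin effect does occur. Let $a:\Z^k\to\C$ be finitely supported, and suppose that its support generates $\Z^k$ as a semigroup. Let $(V_y)_{y\in\Z^k}$ be i.i.d.\ and diffuse. For $g\in\R^k$, define an operator on $\ell^2(\Z^k)$ and its potential by
\[
 (H_g)_{yy'}=a(y'-y)\,e^{g\cdot(y'-y)}+V_y\mathbf 1_{\{y=y'\}}\,,\qquad
 U(z,g)=\E\langle\delta_0,\log|H_g-z|\,\delta_0\rangle\,.
\]
The Hatano--Nelson model is the case of nearest-neighbour hopping and real $V$. A sequence of finite sets $\Lambda\subset\Z^k$ is \emph{van Hove} if $|\partial\Lambda|/|\Lambda|\to0$.

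\begin{theorem}\label{thm:lattice}
In every dimension $k\geq1$, the following limits hold weakly in probability.
\begin{enumerate}
\item[(a)] On the tori $(\Z/L\Z)^k$, the eigenvalue distribution of $H_0$ converges to $(2\pi)^{-1}\Delta_zU(z,0)$.
\item[(b)] For the restrictions of $H_0$ to any van Hove sequence, it converges to
\[
 \frac1{2\pi}\Delta_z\inf_{g\in\R^k}U(z,g)\,.
\]
\end{enumerate}
\end{theorem}

Part (b) is the disordered form of the amoeba formula, which Wang, Song and Wang \cite{WSW} proposed on physical grounds. In particular, the limit does not depend on the shape of the domain.

For regular digraphs we obtain a directed version of McKay's theorem, with no symmetry or expansion assumption. Call a sequence of $d$-regular digraphs \emph{locally tree-like} if, for each $r$, the underlying undirected multigraph has $o(N)$ cycles of length at most $r$. Let $\Gamma$ be the free group on $d$ generators, and define characteristic subgroups by
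\begin{equation}\label{chain}
 \Gamma_0=\Gamma\,,\qquad \Gamma_{n+1}=[\Gamma_n,\Gamma_n]\,\Gamma_n^{q_n}\,,\qquad
 q_n=(2N_n)^{N_n}\,,\qquad N_n=[\Gamma:\Gamma_n]\,.
\end{equation}

\begin{theorem}\label{thm:okm}
Fix $d\geq2$.
\begin{enumerate}
\item[(a)] Take any locally tree-like sequence of $d$-regular digraphs without loops or multiple arcs. Multiply the nonzero entries of the adjacency matrix by independent uniform phases. Then the eigenvalue distribution converges to $\mu_d$ weakly in probability.
\item[(b)] The eigenvalue distributions of the $0/1$ adjacency matrices of the Cayley digraphs of $\Gamma/\Gamma_n$, with respect to the free generators, converge weakly to $\mu_d$.
\end{enumerate}
\end{theorem}

The usual approach to such results is Girko's Hermitization \cite{Girko}. Convergence in $*$-moments controls $\log\det((X-z)^*(X-z)+\eta^2)$ for fixed $\eta>0$, and the difficulty is to remove $\eta$. This is normally done by bounding the small singular values. In the Hermitian case the Wegner estimate gives such a bound for every matrix with a diffuse diagonal. The example of the open chain shows that no such bound can hold in the non-Hermitian case.

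Our second main result is a substitute that does hold for every matrix. For $\phi\in\R^N$, which we call a \emph{gauge}, let $X^\phi$ be the matrix with entries $X_{ij}e^{\phi_j-\phi_i}$. It is similar to $X$. Put
\[
 \cU(X)=\frac1N\E\log|\det X|\,,\qquad
 \cF_\eta(X,\phi)=\frac1{2N}\E\log\det\big((X^\phi)^*X^\phi+\eta^2\big)\,.
\]

\begin{theorem}\label{thm:gauge}
There are constants $C,\eta_0>0$, depending only on $K$ and $s$, such that for every $N$, every disordered $N\times N$ matrix $X$, and every $0<\eta\leq\eta_0$,
\[
 0\leq\inf_{\phi\in\R^N}\cF_\eta(X,\phi)-\cU(X)\leq C\,\frac{\log\log(1/\eta)}{\log(1/\eta)}\,.
\]
\end{theorem}

There is no assumption on the size, number or position of the deterministic entries. The infimum is outside the expectation, so the gauge is deterministic, and it is the infimum of a convex function. Theorem~\ref{thm:gauge} answers Problem~\ref{prob} for sparse disordered matrices: $\cU(X_N-z)$ converges to $U_x(z)$ if and only if
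\begin{equation}\label{criterion}
 \liminf_{N\to\infty}\ \inf_\phi\cF_\eta(X_N-z,\phi)\geq U_x(z)\qquad\text{for every }0<\eta\leq1/2\,.
\end{equation}

Continuity of the disorder is essential to our proofs. They do not cover Bernoulli potentials, and they do not reprove the theorem of \cite{HH}. Our only limit law for unweighted digraphs with no added noise is Theorem~\ref{thm:okm}(b).

\subsection*{Other related works}
Goldsheid and Khoruzhenko \cite{GK1,GK2} found the limiting spectrum of random non-Hermitian tridiagonal matrices by transfer matrices. The one-dimensional problem with open boundaries and no disorder goes back to Schmidt and Spitzer \cite{SS}. We are not aware of an earlier proof of Theorem~\ref{thm:lattice} for $k\geq2$, apart from cases that reduce to a normal operator.

\'Sniady \cite{Sniady} showed that a vanishing full Gaussian perturbation restores the Brown measure. See \cite{BPZ} for much smaller perturbations of Toeplitz matrices. Corollary~\ref{cor:noise} uses only $N$ diagonal variables, but gives no rate. Kammeyer \cite{Kammeyer} recently disproved the determinant approximation conjecture for finite quotients of groups. Theorem~\ref{thm:brown}(i) shows that the approximation holds once a diffuse potential is added.

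Other recent limit laws concern mean-field models. Sah, Sahasrabudhe and Sawhney \cite{SSS} treated sparse i.i.d.\ matrices, and \cite{Han,CKMYZ} treat polynomials in Gaussian matrices. Han and Song \cite{HS} use a second-moment method for matrices with a variance profile. Our proof of Theorem~\ref{thm:okm}(a) is also a second-moment argument. It combines the count of Karmarkar, Karp, Lipton, Lov\'asz and Luby \cite{KKLLL} with the permanent inequality of Schrijver and Gurvits \cite{Schrijver,GurvitsBethe}.

The proof of Theorem~\ref{thm:gauge} uses fractional moments in the manner of Aizenman and Molchanov \cite{AM}, and coefficient inequalities in the manner of Mahler \cite{Mahler}. It also uses the capacity method of Gurvits \cite{Gurvits}. Lemma~\ref{lem:rounding} is a variant of the inequalities of Anari and Oveis Gharan \cite{AOG} and of Straszak and Vishnoi \cite{SV}.

\subsection{Outline of proof}
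\subsubsection*{The gauge formula}
The regularized determinant is a sum of squares of minors of $X$. Diagonal disorder shows that the \emph{principal} minors are not much larger than $\det X$. Other minors can be exponentially larger, which is how small singular values arise.

Consider a probability distribution on minors under which each index is deleted as often from the rows as from the columns. Real stability shows that the geometric mean of the minors under such a distribution is controlled by principal minors. We apply linear programming duality to the \emph{expected} logarithms of the minors. The dual variable is a deterministic gauge in which all these expectations are under control at once. A moment bound then allows us to sum over the minors.

\subsubsection*{Removing the gauge}
In cases (i) and (ii) of Theorem~\ref{thm:brown}, convexity shows that $\phi=0$ is optimal. In general, a good gauge has bounded gradient on average. On an expander it is therefore bounded on most sites, and a bounded gauge only changes the value of $\eta$. On a box, averaging the gauge over translations makes it affine, and its slope is the parameter $g$.

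\subsubsection*{Trees}
With phases on the arcs, the second moment of the determinant is a permanent. The fourth moment exceeds its square by at most $e^{o(N)}$ when there are few short cycles. Interpolation then bounds the expected logarithm from below. Homology covers turn the random phases into deterministic digraphs.

\subsection*{Organization}
Section~\ref{sec:inputs} contains the estimates on minors. Theorem~\ref{thm:gauge} is proved in Section~\ref{sec:gauge}. Section~\ref{sec:brown} deduces Theorem~\ref{thm:brown} and Corollary~\ref{cor:noise}. Sections~\ref{sec:lattice} and~\ref{sec:okm} prove Theorems~\ref{thm:lattice} and~\ref{thm:okm}.

\section{Minors, diffuse variables, and stable polynomials}\label{sec:inputs}

\subsection*{Notation}
We write $[N]=\{1,\dots,N\}$. The submatrix of $X$ with rows $I$ and columns $J$ is $X[I,J]$, and $X_T=X[T,T]$. For $|I|=|J|$ put
\[
 X(I,J)=\det X[I^c,J^c]\,,\qquad \phi(I)=\sum_{i\in I}\phi_i\,.
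\]
The empty determinant is one. Let $h(\alpha)=-\alpha\log\alpha-(1-\alpha)\log(1-\alpha)$. Constants $C$ depend only on $K$ and $s$. When we work with $X-z$, we enlarge $K$, so that the constants also depend on a bound for $|z|$.

\subsection{The regularized determinant}
The Cauchy--Binet formula gives
\begin{equation}\label{CB}
 \det\big((X^\phi)^*X^\phi+\eta^2\big)
 =\sum_{|I|=|J|}\eta^{2|I|}e^{2\phi(I)-2\phi(J)}|X(I,J)|^2\,.
\end{equation}

\begin{lemma}\label{lem:basic}
Let $X$ be admissible.
\begin{enumerate}
\item[(a)] The function $\phi\mapsto\cF_\eta(X,\phi)$ is convex, is unchanged by adding a constant to $\phi$, and is at least $\cU(X)$.
\item[(b)] For $T\subset[N]$, we have $N\cF_\eta(X,\phi)\geq|T|\,\cF_\eta(X_T,\phi|_T)+(N-|T|)\log\eta$.
\item[(c)] If $\|\phi\|_\infty\leq B$, then $\cF_\eta(X,\phi)\geq\cF_{\eta e^{-2B}}(X,0)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The logarithm of a sum of exponentials of linear functions is convex. The term $I=J=\varnothing$ of \eqref{CB} is $|\det X|^2$. This proves (a). For (b), keep only the terms with $I,J\supset T^c$. For (c), use $|\phi(I)-\phi(J)|\leq2B|I|$.
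\end{proof}

\begin{lemma}\label{lem:coercive}
Let $X$ be sparse and admissible, with set of strong arcs $\cE$. For $0<\eta\leq1/2$,
\[
 \sum_{(i,j)\in\cE}(\phi_j-\phi_i)_+\leq CN\big(\cF_\eta(X,\phi)+C\log(1/\eta)\big)\,.
\]
\end{lemma}

\begin{proof}
Since the degrees are bounded, we can colour $\cE$ with $C$ colours so that two arcs of the same colour share no endpoint and are not joined by any entry of $X$. Fix a colour, and apply Lemma~\ref{lem:basic}(b) to the set $T$ of endpoints of its arcs. The matrix $X_T$ is a direct sum of $2\times2$ blocks. By \eqref{CB}, the block of $(i,j)$ contributes at least
\[
 \E\log\max\big(\eta^2,\ \eta|X_{ij}|e^{\phi_j-\phi_i}\big)\geq(\phi_j-\phi_i)_+-C-2\log(1/\eta)
\]
to $|T|\cF_\eta(X_T,\phi|_T)$. Here we used $\E\log|X_{ij}|\geq-C$. Now sum over the colours.
\end{proof}

\subsection{Polynomials in diffuse variables}

\begin{lemma}\label{lem:moments}
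Let $F$ be a nonzero polynomial in $M\geq1$ independent diffuse variables, of degree at most one in each. Then $\log|F|$ is integrable, and
\begin{equation}\label{moment}
 \E|F|^p\leq\exp\big(p\,\E\log|F|+Cp^2M\big)\,,\qquad |p|\leq s/2\,.
\end{equation}
In particular, $\E\big|\log|F|-\E\log|F|\big|\leq C\sqrt M$. If $X$ is disordered and $T\subset[N]$, then
\begin{equation}\label{delete}
 \E\log|\det X|\geq\E\log|\det X_T|-C(N-|T|)\,.
\end{equation}
Taking $T=\varnothing$ gives $\cU(X)\geq-C$.
\end{lemma}

\begin{proof}
Let $\xi$ be diffuse and $(a,b)\neq(0,0)$. Put
\[
 Y=\log\frac{|a+b\xi|}{\max(|a|,|b|)}\,.
\]
We have $Y\leq\log(1+K)$. If $|a|\geq2K|b|$, then $Y\geq-\log2$. Otherwise $|b|\geq\max(|a|,|b|)/(2K)$, and $\E e^{-sY}\leq K(2K)^s$. Thus $\E e^{s|Y|}\leq C$ in all cases. It follows that
\begin{equation}\label{onevar}
 \E\log|a+b\xi|\geq\log\max(|a|,|b|)-C\,,\qquad
 \E e^{p(Y-\E Y)}\leq e^{Cp^2}\quad(|p|\leq s/2)\,.
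\end{equation}
Applying the first inequality to one variable at a time proves that $\log|F|$ is integrable. Applying it to the diagonal entries $X_{ii}$ with $i\notin T$ proves \eqref{delete}.

Let $\E_j$ denote integration over the $j$th variable, and $\E_{>j}$ integration over all later ones. The martingale differences of $\log|F|$ are $D_j=\E_{>j}(\log|F|-\E_j\log|F|)$. Diffuse variables have no atoms, so almost surely $F$ is a nonzero affine function of the $j$th variable. Jensen's inequality and \eqref{onevar} give
\[
 \E_je^{pD_j}\leq\E_{>j}\E_je^{p(\log|F|-\E_j\log|F|)}\leq e^{Cp^2}\,.
\]
Multiplying over $j$ proves \eqref{moment}. The bound on the mean deviation follows by taking $p=\pm s/(2\sqrt M)$.
\end{proof}

\begin{lemma}\label{lem:principal}
Let $X$ be disordered. Then $G=X^{-1}$ exists almost surely, and for every $S\subset[N]$,
\[
 \E|\det G_S|^s\leq K^{|S|}\,.
\]
\end{lemma}

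\begin{proof}
Every principal minor of $X$ is a nonzero polynomial in the random entries, and is therefore almost surely nonzero. Write $S=\{i_1,\dots,i_m\}$ and $T_j=[N]\setminus\{i_1,\dots,i_j\}$. By Jacobi's identity,
\[
 \det G_S=\frac{\det X_{T_m}}{\det X}=\prod_{j=1}^m\frac{\det X_{T_j}}{\det X_{T_{j-1}}}
 =\prod_{j=1}^m\frac1{X_{i_ji_j}-a_j}\,,
\]
where $a_j$ does not depend on $X_{i_1i_1},\dots,X_{i_ji_j}$. Integrate over $X_{i_1i_1},\dots,X_{i_mi_m}$ in this order.
\end{proof}

\subsection{Balanced families of minors}
Call a probability measure $\mu$ on the pairs $(I,J)$ with $|I|=|J|$ \emph{balanced} if
\[
 \mu\{i\in I\}=\mu\{i\in J\}=:\alpha_i\qquad\text{for every }i\in[N]\,.
\]

\begin{lemma}\label{lem:rounding}
For every matrix $G\in\C^{N\times N}$ and every balanced $\mu$,
\[
 \sum_{I,J}\mu(I,J)\log|\det G[I,J]|^2\leq\log\sum_{S\subset[N]}|\det G_S|^2+\sum_{i=1}^Nh(\alpha_i)\,.
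\]
\end{lemma}

\begin{proof}
A polynomial is \emph{stable} if it does not vanish when all its variables have positive imaginary part. Identifying two variables, differentiating, and giving a variable a real value all send a stable polynomial to a stable polynomial or to zero \cite[Lemma~2.4]{Wagner}. Consider
\[
 Q_0(x,y)=\det\big(\diag(x)+G\diag(y)G^*\big)
 =\sum_{|I|=|J|}|\det G[I,J]|^2\prod_{i\notin I}x_i\prod_{j\in J}y_j\,.
\]
It is stable, because the matrix has positive definite imaginary part when all variables do. Define
\[
 Q_j=\partial_t\big(Q_{j-1}|_{x_j=y_j=t}\big)\big|_{t=0}\,,\qquad1\leq j\leq N\,.
\]
This operation keeps the terms containing exactly one of $x_j,y_j$. The term $I=J=\varnothing$ always survives. Hence each $Q_j$ is stable and multi-affine, with nonnegative coefficients, and
\[
 Q_N=\sum_S|\det G_S|^2\,.
\]
Put
\[
 \capa Q_j=\inf_{x,y>0}\frac{Q_j(x,y)}{\prod_{i>j}x_i^{1-\alpha_i}y_i^{\alpha_i}}\,.
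\]
The logarithm of $Q_0$ is at least the $\mu$-average of the logarithms of its terms. Since $\mu$ is balanced, $\log\capa Q_0$ is at least the left side of the asserted inequality. It remains to show that
\begin{equation}\label{capstep}
 \capa Q_{j-1}\leq e^{h(\alpha_j)}\capa Q_j\,.
\end{equation}

Give positive values to the variables with index greater than $j$. Then $Q_{j-1}$ becomes a stable polynomial $q=a+bx+cy+exy$ with nonnegative coefficients, and $Q_j=b+c$. We have $ae\leq bc$. Indeed, otherwise $e>0$, and $q$ vanishes when $ex+c=ey+b=\mathrm i\sqrt{ae-bc}$.

Write $\alpha=\alpha_j$. We claim that
\[
 \inf_{x,y>0}\frac{q(x,y)}{x^{1-\alpha}y^\alpha}\leq e^{h(\alpha)}(b+c)\,.
\]
By increasing $b$ and $c$ slightly and passing to the limit, we may assume $b,c>0$. Increasing $a$ and $e$, we may assume $ae=bc$. Then $q=(a+bx)(1+cy/a)$. For $u,v>0$ and $0\leq\beta\leq1$,
\[
 \inf_{x>0}\frac{u+vx}{x^\beta}=e^{h(\beta)}u^{1-\beta}v^\beta\leq u+v\,.
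\]
The infimum in the claim therefore equals $e^{2h(\alpha)}b^{1-\alpha}c^\alpha$, which is at most $e^{h(\alpha)}(b+c)$. This proves the claim, and hence \eqref{capstep}.
\end{proof}

\section{The gauge formula}\label{sec:gauge}

Let $X$ be disordered, and put $m=\E\log|\det X|=N\cU(X)$. Let $\mathcal P$ be the set of pairs $(I,J)$ for which $X(I,J)$ is not identically zero. By Lemma~\ref{lem:moments}, the numbers
\[
 \nu(I,J)=\E\log|X(I,J)|\,,\qquad (I,J)\in\mathcal P\,,
\]
are finite.

\begin{proposition}\label{prop:dual}
For every $0<\eta<1$ there is a deterministic $\phi\in\R^N$ such that, for all $(I,J)\in\mathcal P$,
\begin{equation}\label{dual}
 \nu(I,J)+\phi(I)-\phi(J)+\tfrac12|I|\log\eta\leq m+CN\eta^{s/4}\,.
\end{equation}
\end{proposition}

\begin{proof}
Put $\rho=\eta^{1/4}$ and $G=X^{-1}$. Let $\mu$ be a deterministic balanced measure on $\mathcal P$. Jacobi's identity gives $|\det G[J,I]|=|X(I,J)|/|\det X|$. Apply Lemma~\ref{lem:rounding} to $\rho G$, with the roles of $I$ and $J$ exchanged, and take expectations. We obtain
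\[
 2\sum_{I,J}\mu(I,J)\big(\nu(I,J)-m+|I|\log\rho\big)
 \leq\E\log\sum_S\rho^{2|S|}|\det G_S|^2+\sum_ih(\alpha_i)\,.
\]
By subadditivity of $t\mapsto t^{s/2}$, Jensen's inequality and Lemma~\ref{lem:principal}, the first term on the right is at most
\[
 \frac2s\log\sum_S\rho^{s|S|}\,\E|\det G_S|^s\leq\frac{2N}s\log(1+K\rho^s)\,.
\]
For the second term, use $h(\alpha)+\alpha\log\rho^2\leq\log(1+\rho^2)$ and $\sum_i\alpha_i=\sum_{I,J}\mu(I,J)|I|$. Together these give
\begin{equation}\label{primal}
 \sum_{I,J}\mu(I,J)\big(\nu(I,J)+\tfrac12|I|\log\eta\big)\leq m+CN\eta^{s/4}\,.
\end{equation}

Maximizing the left side of \eqref{primal} over balanced $\mu$ is a finite linear program. Its constraints are
\[
 \mu\geq0\,,\qquad\sum_{I,J}\mu(I,J)=1\,,\qquad\sum_{I,J}\mu(I,J)(\mathbf 1_I-\mathbf 1_J)=0\,.
\]
It is feasible, since $(\varnothing,\varnothing)\in\mathcal P$. By duality, its value equals the minimum over $\phi\in\R^N$ of the maximum over $\mathcal P$ of the left side of \eqref{dual}. Thus \eqref{primal} implies \eqref{dual}.
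\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gauge}]
The lower bound is Lemma~\ref{lem:basic}(a). For the upper bound, take $\phi$ from Proposition~\ref{prop:dual}, and let $0<p\leq s/2$. Every minor is multi-affine in at most $KN$ diffuse variables. By \eqref{CB}, \eqref{moment} and \eqref{dual},
\begin{align*}
 \E\det\big((X^\phi)^*X^\phi+\eta^2\big)^{p/2}
 &\leq\sum_{(I,J)\in\mathcal P}\eta^{p|I|}e^{p\phi(I)-p\phi(J)}\,\E|X(I,J)|^p\\
 &\leq\exp\big(pm+CpN\eta^{s/4}+Cp^2N\big)\sum_{I,J\subset[N]}\eta^{p(|I|+|J|)/4}\,.
\end{align*}
The last sum equals $(1+\eta^{p/4})^{2N}$. Jensen's inequality now gives
\[
 \cF_\eta(X,\phi)\leq\cU(X)+C\eta^{s/4}+Cp+2p^{-1}\eta^{p/4}\,.
\]
Choose $p=8\log\log(1/\eta)/\log(1/\eta)$, which lies in $(0,s/2]$ for small $\eta$. Then $\eta^{p/4}=(\log(1/\eta))^{-2}$, and the theorem follows.
\end{proof}

\section{Hermitization and the Brown measure}\label{sec:brown}

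\subsection{From determinants to eigenvalues}
Let $X$ be sparse and admissible, and suppose that the entries $X_{i,\pi(i)}$ are diffuse for some permutation $\pi$. Then $\|X\|\leq K^2$. Lemma~\ref{lem:moments} shows that, locally uniformly in $z$,
\begin{equation}\label{conc}
 |\cU(X-z)|\leq C\,,\qquad \E\big|N^{-1}\log|\det(X-z)|-\cU(X-z)\big|\leq CN^{-1/2}\,.
\end{equation}
For $f\in C_c^2(\C)$ and a locally integrable function $u$, Girko's identity therefore gives
\begin{equation}\label{girko}
 \E\Big|\int f\,\dd L_X-\frac1{2\pi}\int u\,\Delta f\,\dd^2z\Big|
 \leq\int|\Delta f(z)|\big(|\cU(X-z)-u(z)|+CN^{-1/2}\big)\,\dd^2z\,.
\end{equation}
The eigenvalues lie in a fixed disc. Thus, if $\cU(X_N-z)\to u(z)$ for every $z$, dominated convergence shows that $L_{X_N}\to(2\pi)^{-1}\Delta u$ weakly in probability.

Suppose that sparse admissible matrices $X_N$ converge to $x$ in $*$-moments. Polynomial approximation gives, for fixed $\eta>0$,
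\begin{equation}\label{reglimit}
 \cF_\eta(X_N-z,0)\longrightarrow U_{x,\eta}(z):=\tfrac12\tau\big(\log(|x-z|^2+\eta^2)\big)\,.
\end{equation}
Since $U_{x,\eta}(z)$ decreases to $U_x(z)$ as $\eta\downarrow0$, we always have
\begin{equation}\label{upper}
 \limsup_{N\to\infty}\cU(X_N-z)\leq U_x(z)\,.
\end{equation}
Together with Theorem~\ref{thm:gauge}, this proves the criterion \eqref{criterion}.

\subsection{Removing the gauge}
The next proposition does not require a diffuse diagonal.

\begin{proposition}\label{prop:noskin}
Let $X_N$ be sparse admissible matrices that converge to $x$ in $*$-moments and satisfy (i), (ii) or (iii) of Theorem~\ref{thm:brown}. Then \eqref{criterion} holds for every $z\in\C$.
\end{proposition}

\begin{proof}
Put $Y=X_N-z$. In case (i), the convex function $\cF_\eta(Y,\cdot)$ is invariant under a transitive group. The average of any gauge over this group is constant, so the infimum is attained at $\phi=0$. In case (ii), the identity $(Y^\phi)^{\mathsf T}=(Y^{\mathsf T})^{-\phi}$ shows that $\cF_\eta(Y,\cdot)$ is even, and again the infimum is attained at zero. In both cases we conclude by \eqref{reglimit}.

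Assume (iii). It suffices to consider gauges with median zero and $\cF_\eta(Y,\phi)\leq\cF_\eta(Y,0)\leq C$. By Lemma~\ref{lem:coercive} and expansion,
\[
 C_\eta N\geq\sum_{(i,j)\in\cE}(\phi_j-\phi_i)_+
 =\int_\R\#\{(i,j)\in\cE:\phi_i\leq t<\phi_j\}\,\dd t
 \geq\frac1K\sum_i|\phi_i|\,.
\]
Let $C_0\geq2$ bound $\|Y\|+1$. Fix $\eps>0$, and put
\[
 B_0=\log(C_0/\eta)\,,\qquad B_1=B_0\exp(2KC_\eta/\eps)\,.
\]
Since $\int_{B_0}^{B_1}\#\{i:|\phi_i|>B\}\,\dd B\leq KC_\eta N$, there is $B\in[B_0,B_1]$ for which the set $T=\{i:|\phi_i|\leq B\}$ satisfies $B|T^c|\leq\eps N$.

Put $\eta'=\eta e^{-2B}$. Parts (b) and (c) of Lemma~\ref{lem:basic} give
\[
 N\cF_\eta(Y,\phi)\geq|T|\,\cF_{\eta'}(Y_T,0)-B|T^c|\,.
\]
The matrices $Y$ and $Y_T\oplus0$ differ by rank at most $2|T^c|$. By interlacing of singular values,
\[
 |T|\,\cF_{\eta'}(Y_T,0)\geq N\cF_{\eta'}(Y,0)-2|T^c|\log(C_0/\eta')\geq N\cF_{\eta'}(Y,0)-6B|T^c|\,.
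\]
Consequently,
\[
 \cF_\eta(Y,\phi)\geq\cF_{\eta''}(Y,0)-7\eps\,,\qquad \eta''=\eta e^{-2B_1}\,.
\]
The number $\eta''$ depends on neither $N$ nor $\phi$. By \eqref{reglimit}, the right side converges to a limit that is at least $U_x(z)-7\eps$. Let $\eps\downarrow0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:brown}]
Apply Theorem~\ref{thm:gauge} to $X_N-z$, use Proposition~\ref{prop:noskin}, and let $\eta\downarrow0$. This gives $\liminf_N\cU(X_N-z)\geq U_x(z)$. By \eqref{upper}, \eqref{conc} and \eqref{girko}, both conclusions follow.

For the last assertion, permute the columns of $X_N-z$ so that the entries in positions $(i,\pi(i))$ lie on the diagonal. The new matrix is disordered and has the same singular values. Its law is invariant under the same transitive group, because $\pi$ commutes with that group. Its optimal gauge is therefore zero, and the same argument applies.
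\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:noise}]
Fix $0<\delta<1$ and put $X_N=A_N+\delta\Theta_N$. This matrix is disordered, with constants depending on $\delta$. By \eqref{CB}, the logarithm of the regularized determinant is subharmonic in each diagonal entry. Averaging over the phases gives
\[
 \cF_\eta(X_N-z,\phi)\geq\cF_\eta(A_N-z,\phi)\,.
\]
Theorem~\ref{thm:gauge} for $X_N-z$ and Proposition~\ref{prop:noskin} for $A_N$ now give $\liminf_N\cU(X_N-z)\geq U_x(z)$.

The function $t\mapsto\frac12\log(t^2+\eta^2)$ is $\eta^{-1}$-Lipschitz. Hence $\limsup_N\cU(X_N-z)\leq U_{x,\eta}(z)+\delta/\eta$ for every $\eta>0$. For $f\in C_c^2(\C)$, the bound \eqref{girko} and Fatou's lemma give
\[
 \limsup_{N\to\infty}\E\Big|\int f\,\dd L_{X_N}-\int f\,\dd\mu_x\Big|
 \leq\int|\Delta f|\,\big(U_{x,\eta}-U_x+\delta/\eta\big)\,\dd^2z\,.
\]
Let $\delta\downarrow0$ and then $\eta\downarrow0$, using that $U_x$ is locally integrable. All the measures are supported in a fixed disc, so the result extends to continuous $f$.
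\end{proof}

\section{Lattices and open boundaries}\label{sec:lattice}

Theorem~\ref{thm:lattice}(a) is a case of Theorem~\ref{thm:brown}(i). We prove part (b).

Fix $z$, and let $X_\Lambda$ be the restriction of $H_0-z$ to $\Lambda$. Choose $K$ so large that every nonzero hopping term is a strong arc. Choose an integer $R$ larger than the range of $a$, such that any two neighbouring sites are joined, in both directions, by paths of strong arcs staying within distance $R$ of them. This is possible by the semigroup assumption.

Put $\phi_g(y)=g\cdot y$. The matrix $X_\Lambda^{\phi_g}$ is the restriction of $H_g-z$. By polynomial approximation, along any van Hove sequence,
\begin{equation}\label{dos}
 \cF_\eta(X_\Lambda,\phi_g)\longrightarrow
 U_\eta(z,g):=\tfrac12\E\big\langle\delta_0,\log(|H_g-z|^2+\eta^2)\,\delta_0\big\rangle\,,
\end{equation}
uniformly for $g$ in bounded sets. The right side decreases to $U(z,g)$ as $\eta\downarrow0$. Write $u(z)=\inf_gU(z,g)$. Lemma~\ref{lem:basic}(a) and \eqref{dos} give
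\begin{equation}\label{boxupper}
 \limsup\cU(X_\Lambda)\leq u(z)\,.
\end{equation}
In particular, $u(z)$ is finite.

\begin{proposition}\label{prop:cube}
Let $\Lambda_L=\{1,\dots,L\}^k$. For every $0<\eta\leq1/2$,
\[
 \liminf_{L\to\infty}\ \inf_\phi\cF_\eta(X_{\Lambda_L},\phi)\geq u(z)\,.
\]
\end{proposition}

\begin{proof}
We may assume $\cF_\eta(X_{\Lambda_L},\phi)\leq C$. Let $\nabla\phi$ denote the discrete gradient. By Lemma~\ref{lem:coercive} and the choice of $R$,
\begin{equation}\label{gradient}
 \sum_{y:\,\operatorname{dist}(y,\Lambda_L^c)>2R}|\nabla\phi(y)|\leq C_\eta L^k\,.
\end{equation}

Fix $\ell$, and let $L$ be large. Consider the concentric cubes whose distance from $\Lambda_L^c$ lies between $\sqrt L$ and $2\sqrt L$. By \eqref{gradient} and the pigeonhole principle, one of them, say $\cA$, has the following property: the sum of $|\nabla\phi|$ over the sites within distance $2k\ell$ of $\partial\cA$ is $O_{\eta,\ell}(L^{k-1/2})$. Define
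\[
 \bar\phi(y)=\frac1{|\cA|}\sum_{b\in\cA}\phi(b+y)\,,\qquad y\in\Lambda_\ell\,.
\]
By \eqref{gradient}, $|\nabla\bar\phi|\leq C_\eta'$, where $C'_\eta$ does not depend on $\ell$. By the choice of $\cA$, the gradient of $\bar\phi$ varies by $O_{\eta,\ell}(L^{-1/2})$ over $\Lambda_\ell$. Hence, up to an additive constant,
\begin{equation}\label{affine}
 \bar\phi=\phi_g+O_{\eta,\ell}(L^{-1/2})\quad\text{on }\Lambda_\ell\,,\qquad\text{for some }|g|\leq C_\eta'\,.
\end{equation}

Fix a residue class modulo $(\ell+R)\Z^k$. The cubes $b+\Lambda_\ell$, with $b\in\cA$ in this class, are disjoint and are not joined by any entry of the matrix. Apply Lemma~\ref{lem:basic}(b) to their union, and average over the residue classes. Translation invariance of the law gives
\[
 \cF_\eta(X_{\Lambda_L},\phi)\geq\frac\theta{|\cA|}\sum_{b\in\cA}\cF_\eta\big(X_{\Lambda_\ell},\phi(b+\cdot)\big)+(1-\theta)\log\eta\,,
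 \qquad\theta=\frac{\ell^k|\cA|}{(\ell+R)^kL^k}\,.
\]
By convexity, the average over $b$ is at least $\cF_\eta(X_{\Lambda_\ell},\bar\phi)$. Let $L\to\infty$ and use \eqref{affine}. With $\theta_\ell=(\ell/(\ell+R))^k$, we obtain
\[
 \liminf_{L\to\infty}\ \inf_\phi\cF_\eta(X_{\Lambda_L},\phi)
 \geq\theta_\ell\inf_{|g|\leq C_\eta'}\cF_\eta(X_{\Lambda_\ell},\phi_g)+(1-\theta_\ell)\log\eta\,.
\]
As $\ell\to\infty$, \eqref{dos} shows that the right side converges to $\inf_{|g|\leq C'_\eta}U_\eta(z,g)\geq u(z)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lattice}(b)]
Proposition~\ref{prop:cube}, Theorem~\ref{thm:gauge} and \eqref{boxupper} give $\cU(X_{\Lambda_L})\to u(z)$.

Now take any van Hove sequence, and fix $L$. Let $T$ be the union of the cubes $b+\Lambda_L\subset\Lambda$ with $b\in(L+R)\Z^k$. Then $X_T$ is a direct sum, and $|T|/|\Lambda|\to\theta_L$. By \eqref{delete},
\[
 \liminf\cU(X_\Lambda)\geq\theta_L\,\cU(X_{\Lambda_L})-C(1-\theta_L)\,.
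\]
Letting $L\to\infty$ and using \eqref{boxupper}, we find $\cU(X_\Lambda)\to u(z)$ for every $z$. The theorem follows from \eqref{girko}.
\end{proof}

\section{The oriented Kesten--McKay law for prescribed digraphs}\label{sec:okm}

The adjacency operator of the $d$-regular directed tree is a sum of $d$ free Haar unitaries. Its Brown measure is $\mu_d$ \cite[Example~5.5]{HL}, and its logarithmic potential is
\[
 U_d(z)=\begin{cases}
 \dfrac12\log d-\dfrac{d-1}2\log\dfrac{d^2-|z|^2}{d^2-d}\,,&|z|\leq\sqrt d\,,\\[2mm]
 \log|z|\,,&|z|\geq\sqrt d\,.
 \end{cases}
\]

\subsection{Random phases}
We use Gurvits's form \cite{GurvitsBethe} of Schrijver's inequality \cite{Schrijver}. If $B$ is a nonnegative matrix and $P$ is a doubly stochastic matrix whose support is contained in that of $B$, then
\begin{equation}\label{bethe}
 \log\per B\geq\sum_{i,j}\Big(P_{ij}\log\frac{B_{ij}}{P_{ij}}+(1-P_{ij})\log(1-P_{ij})\Big)\,.
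\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:okm}(a)]
Let $A$ be the adjacency matrix and $X$ the matrix with phases. By Hall's theorem, $X$ has diffuse entries along some permutation, so \eqref{girko} applies. On a tree the phases can be removed by a diagonal unitary conjugation. Hence $X$ converges in $*$-moments to the adjacency operator of the directed tree. In view of \eqref{upper}, it remains to prove that $\liminf_N\cU(X-z)\geq U_d(z)$.

Put $F=\det(X-z)$ and $\psi(p)=\log\E|F|^p$. Form the bipartite graph on rows and columns that has one edge for each arc and one diagonal edge for each vertex. The terms of $F$ are indexed by its perfect matchings. A matching is determined by the arcs it uses, so distinct terms are orthogonal. Therefore
\[
 \psi(2)=\log\per(|z|^2I+A)\,.
\]
Apply \eqref{bethe} with $P=\beta I+(1-\beta)A/d$. This gives
\[
 \frac{\psi(2)}N\geq\beta\log\frac{|z|^2}\beta+(1-\beta)\log d+(d-1+\beta)\log\frac{d-1+\beta}d\,.
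\]
Take $\beta=(d-1)|z|^2/(d^2-|z|^2)$ if $|z|\leq\sqrt d$, and $\beta=1$ otherwise. In both cases the right side equals $2U_d(z)$. Thus
\begin{equation}\label{second}
 \psi(2)\geq2NU_d(z)\,.
\end{equation}

In the expansion of $\E F^2\overline F^2$, four matchings $M_1,\dots,M_4$ contribute only if $M_1+M_2=M_3+M_4$ as multisets of edges. Given $M_1$ and $M_2$, there are $2^c$ such pairs $(M_3,M_4)$, where $c$ is the number of cycles in $M_1\triangle M_2$. The arcs of each such cycle form a nonempty closed trail in the underlying undirected multigraph. These trails are edge-disjoint and use at most $2N$ arcs in total. Hence, for every $r$, the number $c$ is at most $2N/r$ plus the number of cycles of length at most $r$ in that multigraph. It follows that $c=o(N)$ uniformly in $M_1,M_2$, and
\begin{equation}\label{fourth}
 \psi(4)\leq2\psi(2)+o(N)\,.
\end{equation}

Fix a small $p>0$. Convexity of $\psi$, together with \eqref{second} and \eqref{fourth}, gives
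\[
 \psi(p)\geq\frac{4-p}2\psi(2)-\frac{2-p}2\psi(4)\geq pNU_d(z)-o(N)\,.
\]
On the other hand, \eqref{moment} gives $\psi(p)\leq pN\cU(X-z)+Cp^2N$. Thus $\liminf_N\cU(X-z)\geq U_d(z)-Cp$. Let $p\downarrow0$.
\end{proof}

\subsection{Cayley digraphs}
\begin{proof}[Proof of Theorem~\ref{thm:okm}(b)]
Let $\mathcal G_n$ be the Cayley digraph of $\Gamma/\Gamma_n$, and write $N=N_n$ and $q=q_n$. The fundamental group of the underlying multigraph is $\Gamma_n$. By \eqref{chain}, $\mathcal G_{n+1}$ is the normal cover of $\mathcal G_n$ with deck group $H_1(\mathcal G_n;\Z/q\Z)$. A shortest nontrivial element of $\Gamma_n$ traces a simple cycle, which is nonzero in this homology group. Hence the girth increases strictly with $n$, and part (a) applies to $\mathcal G_n$ for large $n$.

The adjacency matrix $A_{n+1}$ of $\mathcal G_{n+1}$ is the direct sum, over the characters of the deck group, of the twisted adjacency matrices of $\mathcal G_n$. An assignment of $q$th roots of unity to the arcs of $\mathcal G_n$ determines a character by holonomy, and the resulting weighted matrix is unitarily equivalent to the twisted matrix of that character. Every character arises from the same number of assignments. Consequently,
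\[
 L_{A_{n+1}}=\E L_{X'}\,,
\]
where $X'$ carries independent uniform $q$th roots of unity on the arcs of $\mathcal G_n$.

By rounding the phases, couple $X'$ to the matrix $X$ of part (a) so that $\|X-X'\|\leq2\pi d/q$. By \cite{BEK}, the eigenvalues of the two matrices can be matched within distance
\[
 4\big(\|X\|+\|X'\|\big)^{1-1/N}\|X-X'\|^{1/N}=O_d(N^{-1})\,.
\]
Part (a) now gives $\E L_{X'}\to\mu_d$.
\end{proof}

\subsection{The phases cannot be omitted}

\begin{proposition}\label{prop:counter}
For every $d\geq2$, there is a locally tree-like sequence of $d$-regular digraphs whose eigenvalue distributions converge to $\delta_0$.
\end{proposition}

\begin{proof}
Let $m\to\infty$ and $L=m^2$. Take the vertex set $(\Z/L\Z)\times[d]^m$, with arcs only from layer $t$ to layer $t+1$. For $0\leq t<m$, use the de Bruijn arcs
\[
 (t,(a_1,\dots,a_m))\longrightarrow(t+1,(a_2,\dots,a_m,b))\,,\qquad b\in[d]\,.
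\]
Join the other consecutive layers by independent uniformly random simple $d$-regular bipartite graphs.

For fixed $r$, at most $O_r(md^m)$ cycles of length at most $r$ meet the layers $0,\dots,m$. The expected number of the other such cycles is $O_r(L)$, by the usual first-moment count. Both quantities are $o(Ld^m)$. Some choice of the random layers therefore gives a locally tree-like sequence.

The product of the $m$ de Bruijn blocks is the all-ones matrix, so the product of all $L$ blocks has rank at most one. The matrix $A^L$ is block diagonal, and its $L$ blocks are the cyclic rearrangements of this product. Each has at most one nonzero eigenvalue. Thus at most $L$ of the $Ld^m$ eigenvalues of $A$ are nonzero.
\end{proof}

\end{document}
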